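\documentclass[10pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\tg}{\tilde g}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\title{Nondivergence Elliptic Equations in Almost Euclidean Manifolds\\ with Positive Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study uniformly elliptic equations in nondivergence form on noncollapsed manifolds with a lower Ricci bound. In every dimension $n\ge3$ we show that any smooth function without critical points is approximated by solutions, with an ellipticity ratio depending only on $n$. This only requires a $C^0$-small change of the metric, with an arbitrarily small loss in the Ricci lower bound. It follows that the Harnack inequality, the H\"older estimate and the Liouville theorem all fail for a metric on $\R^n$ which has positive Ricci curvature and is bi-Lipschitz to the flat one with constant as close to $1$ as we wish.
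\end{abstract}

\section{Introduction}

We consider the equation
\begin{equation}\label{eq}
Lu:=\tr\big(A\,\Hess_g u\big)=0\quad\text{in }M .
\end{equation}
Here $(M,g)$ is a smooth $n$-dimensional Riemannian manifold without boundary, and for some $\Lambda\ge1$ the coefficients satisfy
\[
\left\{\begin{array}{l}
(i)\ \ A\text{ is a smooth field of $g$-symmetric endomorphisms of }TM;\\
(ii)\ \text{all the eigenvalues of $A$ lie in }[1,\Lambda].
\end{array}\right.\leqno(H_\Lambda)
\]
When $M=\R^n$, Krylov and Safonov \cite{KS} proved that positive solutions in a ball $B_{2R}$ satisfy
\begin{equation}\label{harnack}
\sup_{B_R}u\le C\inf_{B_R}u,\qquad C=C(n,\Lambda).
\end{equation}
This gives a H\"older estimate, and it shows that bounded entire solutions are constant.

On a complete manifold, the condition $\Ric\ge0$ suffices for \eqref{harnack} in the case of the Laplacian \cite{Y}, and more generally for operators in divergence form \cite{SC}. For equation \eqref{eq}, inequality \eqref{harnack} is due to Cabr\'e \cite{Ca}, who assumed nonnegative \emph{sectional} curvature. Kim \cite{K} replaced this hypothesis by upper bounds for $\Delta d$ and $Ld$, where $d$ is the distance from a point. Wang and Zhang \cite{WZ1,WZ2} allowed a negative lower bound on the sectional curvature. Parabolic equations and viscosity solutions are treated in \cite{KKL,KL}.

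Let us recall where curvature enters these proofs. One touches $u$ from below with paraboloids $-d^2(\cdot,y)$, and estimates the Jacobian of the map which sends the contact point to the vertex $y$. This step only needs Ricci curvature. One must also bound $Ld^2$ from above, and for a general $A$ this needs sectional curvature. In the Appendix of \cite{WZ1} the authors express the belief that a Ricci bound alone cannot replace it.

The question is most delicate for \emph{noncollapsed} manifolds. If $\Ric\ge0$ and the volume of balls is almost maximal, then balls of every size are close to Euclidean ones. One may then hope to recover \eqref{harnack} from the flat case by perturbation. To the best of our knowledge, the literature does not decide whether this is possible. The purpose of this paper is to show that it is not, even when the metric tensor itself is uniformly close to the flat one.

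More precisely, for each $n\ge3$ we find $\Lambda=\Lambda(n)$ with the following property (see Theorem \ref{main}). Let $(M,g)$ be arbitrary, let $f\in C^\infty(M)$ have no critical points, and let $\eta$ be a positive continuous function. Then there is a smooth metric $\tg$ with
\begin{equation}\label{close}
(1-\eta)g\le\tg\le(1+\eta)g,\qquad \Ric_{\tg}\ge\Ric_g-\eta g,
\end{equation}
and there is a smooth solution $u$ of an equation \eqref{eq} on $(M,\tg)$, satisfying $(H_\Lambda)$, such that
\begin{equation}\label{approx}
|u-f|\le\eta\quad\text{in }M .
\end{equation}
As a consequence (see Theorem \ref{euclid}), for every $\varepsilon>0$ there is a metric on $\R^n$ with
\begin{equation}\label{bilip}
\Ric_g>0,\qquad (1+\varepsilon)^{-1}g_{\R^n}\le g\le(1+\varepsilon)g_{\R^n},
\end{equation}
for which \eqref{eq} has a bounded positive solution that is not uniformly continuous and violates \eqref{harnack} at every scale. The ellipticity ratio does not depend on $\varepsilon$. Likewise, the Harnack constant is unbounded in every $C^0$ neighborhood of any given metric, with an arbitrarily small loss in the Ricci lower bound (see Corollary \ref{local}).

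Observe that the restriction $n\ge3$ is sharp, since on surfaces Cabr\'e's theorem applies. Some hypothesis on $f$ is also necessary, because of the maximum principle. Our constant $\Lambda(n)$ is large, and we make no claim about operators close to the Laplacian.

We now describe the argument. To obtain an upper barrier close to $f$, we must produce at each point a negative eigenvalue of the Hessian which is not too small compared with the positive ones. Adding small conical cusps achieves this everywhere except in balls around their tips. There the negative eigenvalue has to come from the Christoffel symbols of the new metric. Their size is limited by the amount of Ricci curvature we can spend, and at first they are far too small.

In Section \ref{sec3} we trade one such ball for many balls which are smaller by a factor $s$. Their centers lie in a thin tube. Seen in an anisotropic norm, they form a fine net, and for this reason the upper bound on the Hessian only grows by a factor of order $N^{-1}s^{-1}$, where $N$ is a large parameter. Seen in the Euclidean norm, they lie almost on a line, along which Ricci curvature can be concentrated cheaply when $n\ge3$. For this reason the available Christoffel symbols grow by a factor of order $N^{-1/2}s^{-1}$. In Section \ref{sec4} we repeat this step until the Christoffel symbols catch up. The step is always the same, so the ellipticity ratio does not depend on the number of repetitions. In Section \ref{sec5} we find a smooth solution between an upper and a lower barrier.

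Inserting many almost conical points under a lower curvature bound is a known device. It was used in \cite{DPNZ,MV} to disprove Calder\'on--Zygmund inequalities, and in \cite{HNW} to build Ricci limit spaces with no manifold points. The form of \eqref{close}--\eqref{approx} is in the spirit of the curvature $h$-principles of Lohkamp \cite{Lo}. No result of these papers is used below.

\section{Preliminaries from Riemannian geometry}

From now on $n\ge3$. Points of $\R^n$ are written $x=(y,t)\in\R^{n-1}\times\R$, and $e$ is the first coordinate vector, so that $e\perp\pa_t$. We write $D$ for Euclidean derivatives, $I$ for the Euclidean metric, and $B_R=B(0,R)$. Inequalities between symmetric tensors are meant as quadratic forms, a number $c$ standing for $cI$. The least eigenvalue of $H$ is $\lambda_1(H)$.

Following Calabi \cite{Cal}, we call $\varphi$ an \emph{upper support} of a continuous function $U$ at $x$ if $\varphi$ is smooth near $x$, $\varphi\ge U$ near $x$, and $\varphi(x)=U(x)$. Upper supports can be added. Derivatives of an upper support are always evaluated at the point of contact.

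For a symmetric $2$-tensor $h$ on $\R^n$ and $v\in\R^n$, the linearized Ricci tensor and the linearized Christoffel symbols are
\begin{align*}
\cR(h)_{ij}&:=\tfrac12\big(D_iD_kh_{kj}+D_jD_kh_{ki}-\Delta h_{ij}-D_iD_j\tr h\big),\\
\gamma_v(h)(\xi,\xi)&:=(D_\xi h)(\xi,v)-\tfrac12(D_vh)(\xi,\xi).
\end{align*}

\begin{lemma}\label{pert}
Let $z$ be normal coordinates at $p\in M$. Let $h$ be smooth and compactly supported in $B_4$, with $|h|\le C_1$. For $r>0$ small, set $\tg:=g+r^3h(z/r)$. Then for $|z|<4r$ and every smooth $\psi$,
\begin{align}
\Ric_{\tg}&=\Ric_g+r\,\cR(h)+O\big(r^3(1+|Dh|^2+|D^2h|)\big),\label{ric}\\
\Hess_{\tg}\psi&=\Hess_g\psi-r^2\gamma_{D\psi}(h)+O\big(r^4(1+|Dh|)\,|D\psi|\big).\label{hess}
\end{align}
Here $h$ and its derivatives are evaluated at $z/r$. The smallness of $r$ and the constants in $O(\cdot)$ depend only on $C_1$ and on a compact subset of $(M,g)$ containing $p$.
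\end{lemma}

\begin{proof}
For $|z|<4r$ we have $g-I=O(r^2)$, $Dg=O(r)$ and $D^2g=O(1)$. The tensor $\tg-g$ is $O(r^3)$, with first derivatives $r^2Dh$ and second derivatives $rD^2h$. In coordinates, the Christoffel symbols have the form $g^{-1}*Dg$. The Ricci tensor has the form $g^{-1}*D^2g+g^{-1}*g^{-1}*Dg*Dg$, and the first term reduces to $\cR(g)$ when $g^{-1}$ is replaced by $I$. Subtracting the expressions for $\tg$ and $g$ gives both formulas.
\end{proof}

\section{Barriers at a single scale}\label{sec3}

\subsection{Radial profiles}

We fix
\[
\alpha:=\frac1{4n+8}.
\]
The next lemma concentrates Ricci curvature near a line, or near a point, at a bounded cost elsewhere.

\begin{lemma}\label{conc}
Let $\zeta\in C_c^\infty(B_4)$ with $0\le\zeta\le1$. There exist $\kappa,c>0$, depending only on $n$ and $\zeta$, such that for every $w\in(0,1]$ the tensors
\begin{align*}
T_w&:=-\kappa\,\zeta^2\rho^\alpha\big(|dy|^2+\tfrac\alpha2\,dt^2\big),&\rho&:=(|y|^2+w^2)^{1/2},\\
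S_w&:=-\kappa\,\zeta^2\hat\rho^{\,\alpha}I,&\hat\rho&:=(|x|^2+w^2)^{1/2},
\end{align*}
satisfy
\[
\cR(T_w)\ge c\,\zeta^2\rho^{\alpha-2}-1,\qquad \cR(S_w)\ge c\,\zeta^2\hat\rho^{\,\alpha-2}-1 .
\]
\end{lemma}

\begin{proof}
Let $F=\rho^\alpha$ and $h=-2F(|dy|^2+\frac\alpha2dt^2)$. The mixed components of $\cR(h)$ vanish, and
\[
\cR(h)_{yy}=\big(n-3+\tfrac\alpha2\big)D_y^2F+\Delta F,\qquad \cR(h)_{tt}=\tfrac\alpha2\Delta F .
\]
Moreover,
\[
D_y^2F\ge-\alpha(1-\alpha)\rho^{\alpha-2},\qquad \Delta F\ge\alpha(n-3+\alpha)\rho^{\alpha-2}.
\]
Since $n\ge3$, it follows that $\cR(h)\ge\frac12\alpha^3\rho^{\alpha-2}$. By Young's inequality, and since $\rho\le5$ in $B_4$,
\[
\cR(\zeta^2h)\ge\tfrac12\alpha^3\zeta^2\rho^{\alpha-2}-C\zeta\rho^{\alpha-1}-C\rho^\alpha\ge\tfrac14\alpha^3\zeta^2\rho^{\alpha-2}-C'.
\]
Multiplying by a small constant gives the first inequality. For $F=\hat\rho^{\,\alpha}$ we have
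\[
\cR(-2FI)=(n-2)D^2F+\Delta F\ge(n-1)\alpha^2\hat\rho^{\,\alpha-2},
\]
and we conclude in the same way.
\end{proof}

We shall also use the rounded cusp
\[
q(x):=50\big(|x|^2+\tfrac1{100}\big)^{1/2}-|x|^2-500\qquad(x\in\overline B_{20}).
\]
A direct computation gives
\begin{equation}\label{q}
\begin{gathered}
q<0\ \text{ in }\overline B_{10},\qquad q>100\ \text{ on }\pa B_{20},\qquad q\ge-500,\\
|Dq|\le50,\qquad D^2q\le500,\qquad D^2q(x)(x,x)\le-|x|^2\ \text{ if }|x|\ge1 .
\end{gathered}
\end{equation}

\subsection{Passing to smaller balls}

The following lemma is the heart of the construction. Its key point is the inequality $as\ge2b$.

\begin{lemma}\label{step}
There exist positive constants $s,a,b,C_*$, depending only on $n$, with $s<1$ and
\begin{equation}\label{const}
b\ge2,\qquad as\ge2b,\qquad bs\le\tfrac12,\qquad as^2\le\tfrac12,
\end{equation}
a finite family of disjoint balls $B(x_j,4s)\subset B_2$, a smooth symmetric tensor $h_*$ compactly supported in $B_4$, and a continuous function $U_*\le0$ supported in $\overline B_2$, with the following properties.
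\begin{itemize}
\item[(i)] $\cR(h_*)\ge-1$ in $\R^n$, and $\cR(h_*)\ge2a$ in each $B(x_j,4s)$.
\item[(ii)] At every $x$, the function $U_*$ has an upper support $\varphi$ with $|D\varphi|\le C_*$ and $D^2\varphi\le C_*$, which also satisfies (iii) and (iv).
\item[(iii)] If $x\in B(x_j,4s)$, then $D^2\varphi\le b/16$. If in addition $x\notin B(x_j,s)$, then $\lambda_1(D^2\varphi)\le-1$.
\item[(iv)] If $x\notin\bigcup_jB(x_j,4s)$, then either $\lambda_1(D^2\varphi)\le-1$, or $x\notin\overline B_1$ and $\varphi\equiv0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $N$ be large, depending only on $n$, and set
\[
w:=N^{-2n-2},\qquad s:=\frac w{N^2},\qquad \delta:=\frac{\sqrt w}N,\qquad \|x\|^2:=\frac{|y|^2}w+t^2 .
\]
Note that $|x|\le\|x\|\le|x|/\sqrt w$.

\smallskip
\emph{Step 1: the centers.} Let $Y$ be a maximal $\frac w{2N}$-separated subset of $\{|y|\le w\}$. It has $\ell\le(5N)^{n-1}$ elements. Let $(y_j)_{j\in\mathbb Z}$ run through $Y$ with period $\ell$, and define
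\[
x_j:=(y_j,8wj),\qquad X:=\{x_j:\ |8wj|\le5/2\}.
\]
Then $X$ has at most $1/w$ points, at mutual Euclidean distance at least $8w$.

For $N\ge16\cdot5^{n-1}$ we have $8w\ell\le\delta/2$. Hence, if $|y|\le w$ and $|t|\le2$, some $x_j\in X$ satisfies $|y-y_j|\le\frac w{2N}$ and $|t-8wj|\le\frac\delta2$. Therefore
\begin{equation}\label{net}
d_X(x):=\min_{x_j\in X}\|x-x_j\|<\delta\qquad\text{if }|y|\le w,\ |t|\le2 .
\end{equation}

\smallskip
\emph{Step 2: three kinds of cusps.} Define
\[
P_0:=4|y|-\tfrac12|y|^2+2t^2-5,\qquad G:=\frac{8|y|^2}w-w-\tfrac12|y|^2+2t^2-5 .
\]
Then $P_0\le-7/5$ in $\overline B_1$, $P_0\ge1$ on $\pa B_2$, and $D^2G(\xi,\xi)\le16\|\xi\|^2$. Since $G-P_0=8|y|^2/w-4|y|-w$, we have
\begin{equation}\label{GP}
\begin{gathered}
G\le P_0-w\ \text{ if }|y|\le\tfrac w2,\qquad G>P_0\ \text{ if }|y|\ge w,\\
G\ge P_0-\tfrac32w\ \text{ everywhere}.
\end{gathered}
\end{equation}
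Let $\pi(\tau):=20\delta\tau-9\tau^2$ for $0\le\tau\le\delta$, and $\pi(\tau):=11\delta^2$ for $\tau\ge\delta$. This function is nondecreasing, and $0\le\pi<w$. Set
\[
W:=G+\pi(d_X),\qquad Q_j:=G+\frac{5s}N\,q\Big(\frac{x-x_j}s\Big)\quad\text{in }\overline B(x_j,20s).
\]
We have $0\le\pi(d_X(x))\le20|x-x_j|/N$. So \eqref{q} gives
\begin{equation}\label{QW}
Q_j<W\ \text{ in }\overline B(x_j,10s),\qquad Q_j>W\ \text{ on }\pa B(x_j,20s).
\end{equation}
On $\overline B_2$ define $P:=\min(P_0,W,Q_j)$ in the disjoint balls $\overline B(x_j,20s)$, $x_j\in X$, and $P:=\min(P_0,W)$ elsewhere. By \eqref{QW}, $P$ is continuous. Furthermore, $P\le-7/5$ in $\overline B_1$, and $P\ge1-2w>0$ on $\pa B_2$.

At a point $x\in B_2$ we choose an upper support $\varphi$ of $P$ according to which function attains the minimum.

(a) Suppose $P(x)=P_0(x)$. Then $P_0(x)\le W(x)<G(x)+w$, so $|y|>w/2$ by \eqref{GP}. We take $\varphi=P_0$. Its second derivative in the direction $(y/|y|,0)$ equals $-1$, and $D^2\varphi\le8/w$.

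(b) Suppose $P(x)=W(x)$. Then $G(x)\le P_0(x)$, so $|y|<w$ and \eqref{net} applies. By \eqref{QW}, $x$ lies in none of the balls $\overline B(x_j,10s)$. We take $\varphi=G+\pi(\|\cdot-x_j\|)$, where $x_j$ realizes $d_X(x)$. For $\xi=x-x_j$,
\[
D^2\varphi(\xi,\xi)\le(16-18)\|\xi\|^2\le-2|\xi|^2 .
\]

(c) Suppose $P(x)=Q_j(x)$. Then $x\in B(x_j,20s)$, and we take $\varphi=Q_j$. Since $\frac5{Ns}=\frac{5N}w$, \eqref{q} gives
\[
D^2\varphi\le\frac{16}w+\frac{2500}{Ns}\le\frac{2600}{Ns},
\qquad
\lambda_1(D^2\varphi)\le\frac{16-5N}w\le-1\ \text{ if }|x-x_j|\ge s .
\]

In all cases $|D\varphi|$ and $D^2\varphi$ are bounded above by a constant depending only on $n$ and $N$. In $B(x_j,4s)$ case (b) does not occur, so $D^2\varphi\le2600/(Ns)$ there.

\smallskip
\emph{Step 3: the function $U_*$.} On the convex set $E_j:=\overline B(x_j,4s)\cap\overline B_2$ we have $P=\min(P_0,Q_j)$, which is $50$-Lipschitz there. Thus the sets $P(E_j)$ have total length at most $400s/w<1$. We may therefore choose $c_0\in[0,1]$ such that $P+c_0$ has no zero in any $E_j$. Define
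\[
U_*:=\min(0,P+c_0)\ \text{ in }\overline B_2,\qquad U_*:=0\ \text{ elsewhere}.
\]
This function is continuous, and it is negative in $\overline B_1$.

We retain only those $j$ for which $B(x_j,4s)$ meets $\{U_*<0\}$. For such $j$ we have $P+c_0<0$ on all of $E_j$. Hence $E_j$ misses $\pa B_2$, so $B(x_j,4s)\subset B_2$ and $U_*<0$ in this ball. Where $U_*<0$ we use the supports of Step 2, shifted by $c_0$. Where $U_*=0$ we use $\varphi\equiv0$. Then (ii), (iii) and (iv) hold, provided that
\begin{equation}\label{needb}
\frac b{16}\ge\frac{2600}{Ns}.
\end{equation}

\smallskip
\emph{Step 4: the tensor $h_*$.} Apply Lemma \ref{conc} with a fixed $\zeta$ equal to $1$ in $B_3$. The balls $B(x_j,4w)$, for the retained $j$, are disjoint and contained in $B_3$. In each of them $\rho\le6w$, so that
\[
\cR(T_w)\ge c_1w^{\alpha-2}-1,\qquad c_1:=6^{\alpha-2}c .
\]
Define
\[
h_*:=T_w+c_1w^\alpha\sum_jS_{s/w}\Big(\frac{x-x_j}w\Big).
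\]
The $j$-th term of the sum is supported in $B(x_j,4w)$ and contributes at least $-c_1w^{\alpha-2}$ to $\cR(h_*)$. Hence $\cR(h_*)\ge-1$ everywhere. Since $s^\alpha=N^{-1/2}$, in $B(x_j,4s)$ we obtain
\[
\cR(h_*)\ge c\,c_1(5s)^{\alpha-2}-1=c_2N^{-1/2}s^{-2}-1,
\]
where $c_2>0$ does not depend on $N$. Finally, we choose
\[
a:=N^{-2/3}s^{-2},\qquad b:=N^{-3/4}s^{-1}.
\]
For $N$ large, (i), \eqref{needb} and \eqref{const} all hold.
\end{proof}

\subsection{Removing the last balls}

In the next lemma there are no exceptional balls, because the Christoffel symbols supply the missing negative eigenvalue. Its constants depend on $\theta$, so we shall use it for a single value of $\theta$.

\begin{lemma}\label{last}
There exists $\theta_0=\theta_0(n)>0$ such that for every $\theta\in(0,\theta_0]$ the following holds. There are a smooth symmetric tensor $h_\dagger$, compactly supported in $B_1$, with $\cR(h_\dagger)\ge-1$, and two continuous functions $U_\dagger^\pm\le0$ supported in $\overline B_2$. At every $x$, the function $U_\dagger^\pm$ has an upper support $\varphi$ with $|D\varphi|\le C(n,\theta)$ and $D^2\varphi\le C(n,\theta)$, such that either
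\begin{equation}\label{neg}
\lambda_1\big(D^2\varphi\mp\theta\gamma_e(h_\dagger)\big)\le-1,
\end{equation}
or $x\notin\overline B_1$ and $\varphi\equiv0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{conc} with a fixed $\zeta\in C_c^\infty(B_1)$ equal to $1$ in $B_{3/4}$. Let $h_\dagger:=T_w$, where $w\le1/50$ will be chosen below. We treat the upper sign; for the other one it suffices to replace $e$ by $-e$.

There are $C_2,c_3>0$, independent of $w$, such that $|\gamma_e(h_\dagger)|\le C_2\rho^{\alpha-1}$ everywhere, and
\begin{equation}\label{axial}
\gamma_e(h_\dagger)(\pa_t,\pa_t)=\tfrac{\kappa\alpha}4D_e(\zeta^2\rho^\alpha)\ge c_3\zeta^2w^{\alpha-1}-C_2\qquad\text{if }|y-we|\le\tfrac w2 .
\end{equation}
For the last inequality, note that $y\cdot e\ge w/2$ and $\rho\le2w$ in that region. Set $\theta_0:=\alpha/(3C_2)$. For $0<\sigma\le w$ define
\[
\varrho:=(|y-we|^2+\sigma^2)^{1/2},\qquad\tau:=(t^2+50^{-2})^{1/2},
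\]
\[
P:=100\big(\varrho+\tau-\tfrac74\big)-\varrho^{1+\alpha}-|x|^2 .
\]
In $\overline B_1$ we have $\varrho+\tau\le\sqrt2+\frac3{50}$, so $P<0$. On $\pa B_2$ we have $\varrho+\tau\ge2-\frac1{50}$ and $\varrho^{1+\alpha}\le3$, so $P>0$. Let $U^+_\dagger:=\min(0,P)$ in $\overline B_2$, and $U_\dagger^+:=0$ elsewhere. It is enough to prove that $H:=D^2P-\theta\gamma_e(h_\dagger)$ satisfies $\lambda_1(H)\le-1$ in $B_2$.

Suppose first that $|y-we|\le w/2$. If $|t|\ge1/2$, then $P_{tt}\le-3/2$, and \eqref{axial} gives
\[
H(\pa_t,\pa_t)\le-\tfrac32+\theta C_2\le-1 .
\]
If $|t|\le1/2$, then $\zeta=1$ and $P_{tt}\le5000$. Hence
\[
H(\pa_t,\pa_t)\le5000-\theta\big(c_3w^{\alpha-1}-C_2\big)\le-1,
\]
once $w=w(n,\theta)$ is small enough. We fix such a $w$.

Suppose now that $|y-we|\ge w/2$. Let $\xi$ be the unit vector in the direction $(y-we,0)$, and choose $\sigma$ so that $800\sigma^2\le w^3$. Then
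\[
D^2P(\xi,\xi)\le\frac{100\sigma^2}{\varrho^3}-\alpha\varrho^{\alpha-1}-2\le-1-\alpha\varrho^{\alpha-1}.
\]
Since $\varrho\le3\rho$, we also have $\theta|\gamma_e(h_\dagger)|\le3\theta C_2\varrho^{\alpha-1}\le\alpha\varrho^{\alpha-1}$. Thus $H(\xi,\xi)\le-1$.
\end{proof}

\section{Barriers with uniform ellipticity}\label{sec4}

\subsection{Iteration in the unit ball}

We now combine the two lemmas. The new feature is that the constant $C_1$ below does not depend on $\theta$.

\begin{proposition}\label{iter}
There exist $\theta_1,C_1>0$, depending only on $n$, such that for every $\theta\in(0,\theta_1)$ there are a smooth symmetric tensor $h$, compactly supported in $B_4$, and continuous functions $U^\pm$, supported in $\overline B_2$, with $|h|\le C_1$ and $-C_1\le U^\pm\le0$. At every $x\in B_4$ the following holds.
\begin{itemize}
\item[(i)] For some $k=k(x)\ge1$ we have $\cR(h)\ge k-2$ and $|Dh|^2+|D^2h|\le C_1k$.
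\item[(ii)] $U^\pm$ has an upper support $\varphi$ with $|D\varphi|\le C_1$, and one of two alternatives occurs:
\begin{itemize}
\item[(A)] for some $m\ge1/2$, the form $H:=D^2\varphi\mp\theta\gamma_e(h)$ satisfies
\[
\lambda_1(H)\le-m,\qquad H\le C_1m,\qquad\text{and moreover}\quad\theta|Dh|\le C_1m;
\]
\item[(B)] $x\notin\overline B_1$, $\varphi\equiv0$ and $|Dh|\le C_1$.
\end{itemize}
\end{itemize}
\end{proposition}

\begin{proof}
Take the objects of Lemma \ref{step}, and enlarge $C_*$ so that $|\gamma_e(h_*)|\le C_*$. Set
\[
\theta_1:=\min\Big\{\theta_0,\frac1{16C_*b}\Big\},\qquad Q:=\frac{as}b\ge2 .
\]
Let $h_\dagger$ and $U_\dagger^\pm$ be given by Lemma \ref{last} for the value $\theta_1$. All these objects depend only on $n$, and so do the constants $C$ below.

Given $\theta<\theta_1$, let $J\ge1$ be the least integer with $\theta Q^J\ge\theta_1$. Put $\vartheta:=\theta_1/(\theta Q^J)\in(0,1]$. Define $\mathcal C_0:=\{0\}$ and $\mathcal C_{i+1}:=\{c+s^ix_j:\ c\in\mathcal C_i\}$, where $x_j$ runs over the centers in Lemma \ref{step}. We call the balls $B(c,4s^i)$, $c\in\mathcal C_i$, the cells of level $i$. Cells of the same level are disjoint, and each cell of level $i+1$ lies in one of level $i$. For a function or tensor $V$, write
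\[
V^{(i)}(x):=s^{2i}\sum_{c\in\mathcal C_i}V\Big(\frac{x-c}{s^i}\Big).
\]
We define
\[
h':=\sum_{i<J}a^ih_*^{(i)},\qquad h:=h'+\vartheta a^Jh_\dagger^{(J)},\qquad U^\pm:=\sum_{i<J}b^iU_*^{(i)}+b^J(U_\dagger^\pm)^{(J)}.
\]
By \eqref{const}, both $h$ and $U^\pm$ are bounded by $C$.

Fix $x\in B_4$, and let $j\le J$ be the highest level of a cell containing $x$. The terms of level greater than $j$ vanish near $x$. Summing geometric series, we get
\begin{equation}\label{dh}
|Dh|\le C(as)^j,\qquad|D^2h|\le Ca^j,\qquad|Dh|^2\le Ca^j(as^2)^j\le Ca^j .
\end{equation}
The term of level $j$ contributes at least $-a^j$ to $\cR(h)$. Each level $i<j$ contributes at least $2a^{i+1}$. Thus $\cR(h)\ge-1$ if $j=0$, and $\cR(h)\ge a^j$ if $j\ge1$. This proves (i) with $k=a^j$.

For $i\le j$, let $\varphi_i$ be the upper support at $x$ of the level $i$ term of $U^\pm$, obtained by rescaling the support in Lemma \ref{step} or Lemma \ref{last}. Set $\varphi:=\sum_{i\le j}\varphi_i$. Then $|D\varphi|\le C\sum_i(bs)^i\le C$ and $D^2\varphi_j\le Cb^j$. By Lemma \ref{step}(iii),
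\begin{equation}\label{lower}
\sum_{i<l}D^2\varphi_i\le\frac b{16}\sum_{i<l}b^i\le\frac{b^l}8\qquad\text{for every }l\le j .
\end{equation}
For $i<J$ we have $\theta(as)^i=\theta Q^ib^i\le\theta_1b^i$. Therefore
\begin{equation}\label{gam}
\theta|\gamma_e(h')|\le2C_*\theta_1b^j\le\frac{b^{j-1}}8 .
\end{equation}
If $j=J$ and $x\in B(c,4s^J)$ with $c\in\mathcal C_J$, the choice of $\vartheta$ gives
\[
\theta\gamma_e(h-h')(x)=b^J\theta_1\,\gamma_e(h_\dagger)\Big(\frac{x-c}{s^J}\Big).
\]
Since $\theta Q^J\le Q\theta_1$, in every case we have $H\le Cb^j$ and $\theta|Dh|\le Cb^j$.

Now apply Lemma \ref{step}(iv) if $j<J$, and Lemma \ref{last} if $j=J$. Suppose the first alternative holds there. Then \eqref{lower} and \eqref{gam} give
\[
\lambda_1(H)\le-b^j+\frac{b^j}8+\frac{b^{j-1}}8\le-\frac{b^j}2,
\]
which is (A) with $m=b^j/2$.

Otherwise $\varphi_j\equiv0$ and $x\notin\overline B(c,s^j)$, where $c$ is the center of the level $j$ cell containing $x$. In particular $h=h'$ near $x$. If $j=0$, this is (B), by \eqref{dh}. If $j\ge1$, Lemma \ref{step}(iii) gives $\lambda_1(D^2\varphi_{j-1})\le-b^{j-1}$. Using \eqref{lower} with $l=j-1$ and \eqref{gam}, we find $\lambda_1(H)\le-b^{j-1}/2$. This is (A) with $m=b^{j-1}/2$.
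\end{proof}

\subsection{Barriers on the manifold}

\begin{proposition}\label{barrier}
There exists $C_0=C_0(n)$ with the following property. Let $f\in C^\infty(M)$ have no critical points, and let $\eta>0$ be continuous. Then there are a smooth metric $\tg$ satisfying \eqref{close}, a smooth function $\omega$ with $0<\omega\le\eta$, and continuous functions $Z^\pm$ with $\omega/2\le Z^\pm\le\omega$, such that at every point $Z^\pm\pm f$ has an upper support $\psi$ with
\begin{equation}\label{saddle}
\lambda_1(\Hess_{\tg}\psi)\le-\mu,\qquad\Hess_{\tg}\psi\le C_0\,\mu\,\tg\qquad\text{for some }\mu\ge4 .
\end{equation}
Eigenvalues are taken with respect to $\tg$. Moreover, $\tg-g$ is supported in the interiors of a locally finite family of disjoint compact balls.
\end{proposition}

\begin{proof}
We may assume that $M$ is connected. Let $\varepsilon_0=\varepsilon_0(n)>0$ be a small constant, fixed below. Choose a smooth $\omega$ with
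\[
0<\omega\le\eta,\qquad|\nabla\omega|\le\varepsilon_0|\nabla f| .
\]
For instance, sum the members of a partition of unity with sufficiently small positive coefficients.

We shall use a positive function $r$ on $M$ which is $\frac1{100}$-Lipschitz, and so small that $100r(p)$ is less than the injectivity radius at $p$. Below we impose finitely many further smallness conditions on $r(p)$, each uniform for $p$ in compact sets. All of them hold if $r\le r_0$ for a suitable positive continuous function $r_0$. So we can take
\[
r(p):=\inf_{p'\in M}\{r_0(p')+d(p,p')/100\}.
\]
The constants in $O(\cdot)$ may depend locally on $g,f,\omega$, but not on $r$.

\smallskip
\emph{Step 1: a first layer of cusps.} Take a maximal family of disjoint balls $\overline B(p_i,4r_i)$, where $r_i:=r(p_i)$. By maximality and the Lipschitz bound, the balls $B(p_i,10r_i)$ cover $M$. The balls $\overline B(p_i,20r_i)$ form a locally finite family. If $B(p_j,20r_j)$ meets $B(p_i,4r_i)$, then
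\begin{equation}\label{comp}
0.8\,r_i\le r_j\le1.3\,r_i .
\end{equation}
Let $z_i$ be normal coordinates at $p_i$ in which $\nabla f(p_i)$ is a positive multiple of $e$. Define
\[
\Phi_i:=r_i^{3/2}q(z_i/r_i)\ \text{ in }\overline B(p_i,20r_i),\qquad\Phi:=\min_i\Phi_i,
\]
where the minimum is over the functions defined at the given point. By \eqref{q}, $\Phi$ is negative and continuous, and at each point some $\Phi_j$ is an upper support of $\Phi$. Furthermore, for $r$ small,
\begin{equation}\label{Phi}
\begin{gathered}
|\nabla\Phi_j|=O(r_j^{1/2}),\qquad\Hess_g\Phi_j\le600\,r_j^{-1/2}g,\\
\lambda_1(\Hess_g\Phi_j)\le-r_j^{-1/2}\quad\text{outside }B(p_j,r_j).
\end{gathered}
\end{equation}
The last inequality is obtained along the radial geodesics.

\smallskip
\emph{Step 2: the metric.} Let $K:=12000$ and
\[
\theta^{(i)}:=K^{-1}r_i^{5/2}|\nabla f(p_i)| .
\]
This is less than $\theta_1$ for $r$ small. Let $h_i$ and $U_i^\pm$ be given by Proposition \ref{iter} for $\theta=\theta^{(i)}$. We set
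\[
\tg:=g+\sum_ir_i^3h_i(z_i/r_i),\qquad Z^\pm:=\omega+\Phi+K\sum_ir_i^{3/2}U_i^\pm(z_i/r_i).
\]
The terms of each sum have disjoint supports. For $r$ small we have $\omega/2\le Z^\pm\le\omega$, and the first condition in \eqref{close} holds. By \eqref{ric} and Proposition \ref{iter}(i), in $B(p_i,4r_i)$ we have
\[
\Ric_{\tg}-\Ric_g\ge r_i\big(k-2-O(r_i^2)k\big)I\ge-2r_iI .
\]
This gives the second condition in \eqref{close}.

\smallskip
\emph{Step 3: the Hessian.} Fix $x\in M$, and let $\Phi_j$ support $\Phi$ at $x$. Suppose first that $x$ lies in none of the balls $B(p_i,4r_i)$. Then $\psi:=\pm f+\omega+\Phi_j$ is an upper support, $\tg=g$ near $x$, and
\begin{equation}\label{top}
\Hess_{\tg}\psi=\Hess_g\Phi_j+O(1).
\end{equation}
So \eqref{saddle} follows from \eqref{Phi}, with $\mu$ comparable to $r_j^{-1/2}$.

Suppose now that $x\in B(p_i,4r_i)$. We drop the index $i$ and compute in the coordinates $z$. With $\varphi$ as in Proposition \ref{iter}(ii), we take
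\[
\psi:=\pm f+\omega+\Phi_j+Kr^{3/2}\varphi(z/r).
\]
For $r$ small,
\begin{equation}\label{grad}
\big|D\psi\mp|\nabla f(p)|\,e\big|\le2\varepsilon_0|\nabla f(p)| .
\end{equation}

In case (B) we have $\varphi\equiv0$ and $|Dh|\le C_1$, so \eqref{hess} gives \eqref{top} again. Also $x\notin B(p_j,r_j)$. Indeed, this is part of (B) if $j=i$, and it follows from disjointness if $j\ne i$. We conclude as before.

In case (A), recall that $r^2|\nabla f(p)|=Kr^{-1/2}\theta$. From \eqref{hess} and \eqref{grad} we get
\[
\Hess_{\tg}\psi=\Hess_g\Phi_j+Kr^{-1/2}H+E,\qquad|E|\le C(n)\,\varepsilon_0Kr^{-1/2}\theta|Dh|+O(1).
\]
We fix $\varepsilon_0$ so that $C(n)\varepsilon_0C_1\le1/8$. Since $\theta|Dh|\le C_1m$ and $m\ge1/2$, for $r$ small we have $|E|\le\frac14Kr^{-1/2}m$. By \eqref{comp} and \eqref{Phi},
\[
\Hess_g\Phi_j\le700\,r^{-1/2}I\le\tfrac18Kr^{-1/2}m\,I .
\]
Hence, with respect to $I$, the form $\Hess_{\tg}\psi$ has an eigenvalue at most $-\frac12Kr^{-1/2}m$, and all its eigenvalues are at most $(C_1+1)Kr^{-1/2}m$. As $\tg=I+O(r^2)$, this proves \eqref{saddle}.
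\end{proof}

\section{Approximation by solutions}\label{sec5}

\subsection{The main result}

We need two classical a priori estimates, applied in coordinate charts.
\begin{itemize}
\item[(E1)] Solutions of $a^{ij}D_{ij}v+b^iD_iv=0$ satisfy an interior $C^\beta$ estimate, for some $\beta>0$. It depends only on the domain, the ellipticity constants, $\sup|b|$ and $\sup|v|$. The estimate holds up to the boundary when the domain and the Dirichlet data are smooth. See \cite{KS} and \cite[Corollaries 9.24 and 9.29]{GT}.
\item[(E2)] Let $v\in C^{2,\beta}$ solve $\inf_\sigma\{a_\sigma^{ij}D_{ij}v+b_\sigma^iD_iv+c_\sigma\}=0$ in a ball. Assume that the operators are uniformly elliptic and that $a_\sigma,b_\sigma,c_\sigma$ are uniformly bounded in $C^\beta$. If $\beta$ is small in terms of $n$ and the ellipticity, then $v$ satisfies an interior $C^{2,\beta}$ estimate depending only on these data and on $\sup|v|$. This is Safonov's form of the Evans--Krylov theorem \cite{S}.
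\end{itemize}

\begin{theorem}\label{main}
For every $n\ge3$ there exists $\Lambda=\Lambda(n)$ with the following property. Let $(M,g)$ be an $n$-dimensional Riemannian manifold without boundary, not necessarily complete. Let $f\in C^\infty(M)$ have no critical points, and let $\eta>0$ be continuous. Then there are a smooth metric $\tg$ satisfying \eqref{close}, a field $A$ satisfying $(H_\Lambda)$ with respect to $\tg$, and $u\in C^\infty(M)$ such that
\[
\tr\big(A\,\Hess_{\tg}u\big)=0,\qquad|u-f|\le\eta\qquad\text{in }M .
\]
\end{theorem}

\begin{proof}
We may assume that $M$ is connected. It is noncompact, since $f$ has no critical points. Take $\tg,\omega,Z^\pm$ from Proposition \ref{barrier}. In this proof all geometric quantities refer to $\tg$.

\smallskip
\emph{Step 1: a nonlinear operator.} Let $\nu$ be a smooth concave function on $\R$, with $\nu=0$ on $[0,\infty)$ and $\nu'=1$ on $(-\infty,-1]$. Then $\nu(\tau)\le\min(0,\tau+1)$. For a symmetric form $H$ on $T_xM$, set
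\[
\cN(H):=\int_{|\xi|=1}\nu\big(H(\xi,\xi)\big)\,d\xi,
\]
where $d\xi$ is the normalized measure on the unit sphere. The function $\cN$ is smooth, concave and nonpositive. It vanishes at $0$, and its derivative has eigenvalues in $[0,1]$.

Suppose that $\lambda_1(H)\le-\mu$ and $H\le C_0\mu\tg$ with $\mu\ge4$. Then $H(\xi,\xi)\le-\mu/2$ on a spherical cap whose size depends only on $n$. Hence $\cN(H)\le-c(n)\mu$, while $\tr H\le nC_0\mu$. So we can fix $\Theta=\Theta(n)$ such that
\begin{equation}\label{strict}
\tr H+\Theta\,\cN(H)<0\qquad\text{for all such }H .
\end{equation}

Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,\frac14]$ and $\chi=1$ on $[\frac12,\infty)$. Put $\chi^\pm(x,v):=\chi\big(\pm(v-f(x))/\omega(x)\big)$. For $\lambda\in[0,1]$ define
\[
F_\lambda(x,v,H):=\tr H+\lambda\Theta\big[\chi^+(x,v)\,\cN(H)-\chi^-(x,v)\,\cN(-H)\big].
\]
Then $F_\lambda$ is smooth, $F_\lambda(x,v,0)=0$ and $\pa_vF_\lambda\le0$. Moreover, $\pa_HF_\lambda$ has eigenvalues in $[1,\Lambda]$, where $\Lambda:=1+\Theta$. Consequently, any solution of $F_\lambda(x,u,\Hess u)=0$ solves the linear equation
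\begin{equation}\label{lin}
\tr(A\Hess u)=0,\qquad A:=\int_0^1\pa_HF_\lambda(x,u,\tau\Hess u)\,d\tau ,
\end{equation}
and $A$ has eigenvalues in $[1,\Lambda]$.

\smallskip
\emph{Step 2: the Dirichlet problem.} Let $\Omega\Subset M$ be a smooth domain. We solve
\begin{equation}\label{dir}
F_\lambda(x,u,\Hess u)=0\ \text{ in }\Omega,\qquad u=f\ \text{ on }\pa\Omega,
\end{equation}
by the continuity method in $C^{2,\beta}(\overline\Omega)$, with $\beta$ small. For $\lambda=0$ this is the Laplace equation. Since $\pa_vF_\lambda\le0$, the linearized problem is uniquely solvable. Thus the set of $\lambda$ for which \eqref{dir} has a solution is open.

By \eqref{lin}, the maximum principle and (E1), solutions are bounded in $C^\beta(\overline\Omega)$, uniformly in $\lambda$. Hence both functions $\chi^\pm(x,u(x))$ vanish in a fixed neighborhood of $\pa\Omega$. There $u$ is harmonic, and the boundary Schauder estimate applies.

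For the same reason, on each ball of a fixed small radius at least one of the two functions vanishes identically. Now $\nu$ is the infimum of its tangent lines at the points of $[-1,0]$. So in a local orthonormal frame $\cN$ is an infimum of affine functions with bounded coefficients. Regarding $\chi^\pm(x,u(x))$ as given $C^\beta$ coefficients, we see that $u$ or $-u$ solves an equation as in (E2) on such a ball.

This gives a uniform bound in $C^{2,\beta}(\overline\Omega)$. Therefore \eqref{dir} has a solution $u_\Omega$ for $\lambda=1$.

\smallskip
\emph{Step 3: comparison and passage to the limit.} We claim that
\begin{equation}\label{between}
f-Z^-\le u_\Omega\le f+Z^+\quad\text{in }\Omega .
\end{equation}
Suppose that $u_\Omega-f-Z^+$ has a positive maximum at $x$. Then $x\in\Omega$, and $\chi^+=1$, $\chi^-=0$ at $(x,u_\Omega(x))$. Let $\psi$ be the upper support of $f+Z^+$ at $x$ given by Proposition \ref{barrier}. Then $\Hess u_\Omega\le\Hess\psi$ at $x$. By \eqref{saddle} and \eqref{strict},
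\[
0=\tr\Hess u_\Omega+\Theta\,\cN(\Hess u_\Omega)\le\tr\Hess\psi+\Theta\,\cN(\Hess\psi)<0,
\]
a contradiction. The lower bound follows in the same way, using $-u_\Omega$ and $Z^--f$.

Now let $\Omega$ exhaust $M$. By \eqref{between}, the interior estimates of Step 2 are uniform on compact sets. So a subsequence converges in $C^2_{loc}$ to a function $u\in C^{2,\beta}_{loc}(M)$, with $F_1(x,u,\Hess u)=0$ and $|u-f|\le\omega\le\eta$. Since $F_1$ is smooth and elliptic, $u$ is smooth by \cite[Lemma 17.16]{GT}. The field $A$ in \eqref{lin} is then smooth as well.
\end{proof}

\subsection{Failure of the Harnack and Liouville theorems}

\begin{theorem}\label{euclid}
Let $n\ge3$, and let $\Lambda=\Lambda(n)$ be as in Theorem \ref{main}. For every $\varepsilon>0$ there are a complete smooth metric $g$ on $\R^n$ satisfying \eqref{bilip}, a field $A$ satisfying $(H_\Lambda)$, and a smooth solution $u$ of \eqref{eq} in $\R^n$, such that:
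\begin{itemize}
\item[(i)] $0<u<5$, and $u$ is not constant;
\item[(ii)] $u$ is not uniformly continuous;
\item[(iii)] for every $R>0$,
\[
\sup_{p\in\R^n}\ \frac{\sup_{B_R(p)}u}{\inf_{B_R(p)}u}=\infty .
\]
\end{itemize}
\end{theorem}

\begin{proof}
Let $g_0$ be the metric induced on the graph of $x\mapsto\varepsilon'(1+|x|^2)^{1/2}$, with $\varepsilon'>0$ small. It has positive sectional curvature, and $I\le g_0\le(1+\varepsilon'^2)I$. In the standard coordinates $x_1,\dots,x_n$, let
\[
f(x):=\frac\pi2+\arctan\big(x_1e^{x_2^2}\big).
\]
This function has no critical points, since $D_1f>0$. Apply Theorem \ref{main} to $g_0$ and $f$, with
\[
\eta:=\min\Big\{\varepsilon',\ \frac f2,\ \frac12\lambda_1(\Ric_{g_0})\Big\},
\]
the eigenvalue being taken with respect to $g_0$. The resulting metric satisfies \eqref{bilip} if $\varepsilon'$ is small, so it is complete. Also $f/2\le u\le3f/2$.

Consider the points $p_l^\pm:=(\pm e^{-l^2/2},l,0,\dots,0)$. As $l\to\infty$ their distance tends to $0$, while $u(p_l^-)\to0$ and $\liminf u(p_l^+)\ge\pi/2$. All three statements follow.
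\end{proof}

The same phenomenon occurs near any metric and in any fixed small ball.

\begin{corollary}\label{local}
Let $(M,g)$ have dimension $n\ge3$, let $p\in M$, and let $3R$ be less than the injectivity radius at $p$. There are smooth metrics $g_l$, equal to $g$ outside $B_{3R}(p)$, such that $g_l\to g$ uniformly and $\Ric_{g_l}\ge\Ric_g-g/l$. There are also smooth positive functions $u_l$, each solving an equation \eqref{eq} on $(B_{2R}(p),g_l)$ under $(H_{\Lambda(n)})$, such that
\[
\frac{\sup_{B_R(p)}u_l}{\inf_{B_R(p)}u_l}\to\infty .
\]
Here all balls are taken with respect to $g$.
\end{corollary}

\begin{proof}
Let $z_1$ be the first normal coordinate at $p$. Apply Theorem \ref{main} on $B_{3R}(p)$, with $f=e^{lz_1}$ and $\eta=\min\{1/l,f/2\}$. By Proposition \ref{barrier}, the metric is changed only inside a locally finite family of disjoint compact balls. Keep the change in the finitely many balls which meet $\overline B_{2R}(p)$, and discard it in the others. The resulting metric extends by $g$ to all of $M$. The solution satisfies $f/2\le u_l\le3f/2$, so the ratio is at least $e^{2lR}/3$.
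\end{proof}

In particular, after rescaling by factors tending to $1$, we see that no uniform Harnack inequality for \eqref{eq} holds on the class of metrics on $\mathbb S^n$, $n\ge3$, which satisfy $\Ric\ge n-1$ and lie in a given $C^0$ neighborhood of the round metric.

\end{document}
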